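\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\laa}{\langle\!\langle}
\newcommand{\raa}{\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}

\title[Internal DLA on cylinders]{Internal DLA on cylinders: Gaussian limits without symmetry and sharp maximal fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bou-Rabee, Silvestri and Yadin proved that the average fluctuations of internal DLA on $V_N\times\Z$ are given by a Gaussian free field when the base is vertex-transitive and its relaxation time is much larger than $\log^2N$. We obtain this limit for the centred cluster over any symmetric base chain whose relaxation time diverges, jointly in time and also in the stationary regime. We then determine the order of the maximal fluctuations over every vertex-transitive base. It is $\sqrt{g\log N}$ for an explicit spectral sum $g$, which gives $\log N$ for cycles and $\sqrt{\log N}$ for higher-dimensional tori, hypercubes and expanders. The same method shows that the logarithmic fluctuation bound for internal DLA in $\Z^2$ is sharp.
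\end{abstract}

\maketitle

\section{Introduction}
In Internal Diffusion Limited Aggregation (IDLA), particles leave a source one after another, and each walks at random until it finds a vacant site, where it stays. The model is due to Meakin and Deutch~\cite{MD} and to Diaconis and Fulton~\cite{DF}. With a point source in $\Z^d$ the cluster is asymptotically a ball~\cite{LBG}. Its maximal deviation from the ball of radius $r$ is $O(\log r)$ for $d=2$ and $O(\sqrt{\log r})$ for $d\ge3$ \cite{JLS1,JLS2,AG1,AG2}. The second bound is attained~\cite{AG3}, and whether the first is attained has been an open question. Averages of the deviation converge to a variant of the Gaussian Free Field (GFF)~\cite{JLS3}, and on the cylinder $\Z_N\times\Z$ to the GFF itself~\cite{JLS4}.

Bou-Rabee, Silvestri and Yadin~\cite{BSY} extended the last result to cylinders $V_N\times\Z$. They assume that the base is vertex-transitive, and that the scale $a_N$, which is of the order of the square root of the relaxation time, is much larger than $\log N$. They raise the case of non-homogeneous bases as a question. We remove both assumptions, and we replace their bound on the maximal fluctuations by one of the correct order.

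\subsection{Statement of results}
Let $V=V_N$ be a set of $N$ points and let $P=P_N$ be a symmetric irreducible stochastic matrix on $V$. Let $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_N$ be its eigenvalues. Let $f_1\equiv1,f_2,\dots,f_N$ be real eigenfunctions, orthonormal for the uniform probability measure. The \emph{cylinder walk} on $V\times\Z$ steps up or down with probability $1/4$ each, and otherwise moves horizontally according to $P$.

Put $R_k=\{(x,y):y\le k\}$ and $A(0)=R_0$. The cluster $A(t)$ is obtained from $A(t-1)$ by adding the exit site $X_t$ of an independent cylinder walk $S^t$, started uniformly on level $0$. Write $A_+(t)=A(t)\setminus R_0$ and
\[
D_T=\mathbf 1_{A(T)}-\mathbf 1_{R_{T/N}},\qquad \laa D_T,\varphi\raa=\sum_uD_T(u)\varphi(u).
\]
The maximal fluctuation $\Delta(T)$ is the largest value of $|y-T/N|$ over sites $(x,y)$ with $D_T(x,y)\ne0$, and is $0$ if there are none. Define $q_k\ge0$ by $\cosh q_k=2-\lambda_k$, so that $q_k\asymp\sqrt{1-\lambda_k}$, and set
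\[
\kappa_r=\max_{x\in V}\frac1N\sum_{k\ge2}e^{-rq_k}f_k(x)^2,\qquad g(s)=1+\sum_{1\le r\le s}\kappa_r .
\]
For a vertex-transitive base and $s\ge1$ this gives
\begin{equation}\label{eq:gtrans}
g(s)\asymp1+\frac1N\sum_{k\ge2}\min\big\{s,(1-\lambda_k)^{-1/2}\big\}.
\end{equation}

\begin{Theorem}\label{th:max}
Let $g=g(\max\{T/N,\log N\})$.
\begin{itemize}
\item[(a)] For every $\nu>0$ there are $C$ and $N_0$, depending only on $\nu$, such that for all $N\ge N_0$, all $P$ and all $T\ge0$,
\[\PP\Big(\Delta(T)>C\sqrt{g\log(Ng)}\Big)\le N^{-\nu}.\]
\item[(b)] There are absolute constants $c,C>0$ with the following property. If $P$ is the lazy simple random walk on a connected vertex-transitive graph and $T\ge N\log N$, then
\[\PP\Big(c\sqrt{g\log N}\le\Delta(T)\le C\sqrt{g\log N}\Big)\to1\]
as $N\to\infty$, uniformly in the graph and in $T$.
\end{itemize}
\end{Theorem}

For lazy simple random walk on any connected regular graph we have $g\le C\log N$, by~\eqref{eq:regular} below. Hence $\Delta(T)=O(\log N)$ at each time $T$, however large. The bound of~\cite{BSY} concerns transitive bases and polynomial times. It is never smaller than $\log N$, and on $\Z_n^d$ at time $T\asymp Nn$ it is of order $\sqrt{n\log n}$.

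Our main result concerns average fluctuations.

\begin{Theorem}\label{th:GFF}
Let $(P_N)$ be any sequence of symmetric irreducible kernels and let $a_N\to\infty$. Fix $K\ge2$ and suppose that $a_N\sqrt{2(1-\lambda_k)}\to\gamma_k\in[0,\infty)$ for $2\le k\le K$.
\begin{itemize}
\item[(a)] Let $T/(Na_N)\to y_0\in(0,\infty)$, and let $\varphi(x,y)=\sum_{k=2}^K\alpha_k(y/a_N)f_k(x)$ with each $\alpha_k$ bounded and continuous at $y_0$. Then
\[
\frac{\laa D_T-\E D_T,\varphi\raa}{\sqrt{Na_N}}\ \Rightarrow\ \mathcal N\Big(0,\ \sum_{k=2}^K\alpha_k(y_0)^2\int_0^{y_0}e^{-2\gamma_ky}\,dy\Big).
\]
\item[(b)] Put $\xi^N_k(T)=(Na_N)^{-1/2}\laa D_T-\E D_T,f_k\raa$. The processes $y\mapsto\xi_k^N(\lfloor Na_Ny\rfloor)$, $2\le k\le K$, converge jointly in finite-dimensional distributions to independent Ornstein--Uhlenbeck processes $d\xi_k=-\gamma_k\xi_k\,dy+dW_k$ with $\xi_k(0)=0$.
\item[(c)] If $\gamma_2>0$ and $T_N/(Na_N)\to\infty$ at any rate, then the processes $y\mapsto\xi^N_k(T_N+\lfloor Na_Ny\rfloor)$ converge in the same sense to the stationary versions.
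\end{itemize}
\end{Theorem}

The processes in (b) are the horizontal modes of the Dirichlet GFF on a half-cylinder; see~\cite[Section~1.2]{BSY}. The convergence of eigenvalues serves only to name the limit, since the underlying approximation (Proposition~\ref{pr:linear}) is uniform in $P$.

\begin{Remark}
For a transitive base, $\PP((x,y)\in A(T))$ does not depend on $x$, so the centring has no effect. If also $a_N\gg\log N$, then $\Delta(T)=o(a_N)$ with high probability, and the values of $\alpha_k$ away from $y_0$ are irrelevant. Thus (a) contains the main theorem of~\cite{BSY}. We do not claim that the centring can be dropped for other bases. Nor do we identify the constants in Theorem~\ref{th:max}(b).
\end{Remark}

\subsection{Examples}
By~\eqref{eq:gtrans} and Theorem~\ref{th:max}(b), the typical order of $\Delta(T)$ for $T\ge N\log N$ is as follows.
\begin{center}
\begin{tabular}{l|l}
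Base & $\Delta(T)$\\ \hline
$\Z_N$ & $\sqrt{\log N\cdot\log\min\{T/N,N\}}$\\
$\Z_n^d$ ($d\ge2$ fixed), hypercubes, transitive expanders & $\sqrt{\log N}$\\
$\Z_L\times\Z_n$, with $L\le n$ and $T\ge Nn$ & $\sqrt{\log N}+L^{-1/2}\log N$
\end{tabular}
\end{center}
Theorem~\ref{th:GFF} applies to the hypercube, where $a_N\asymp\sqrt{\log N}$ is no larger than these maximal fluctuations. It also covers boxes with free boundary and graphs with non-homogeneous conductances.

On tori we obtain convergence of the whole field. Take $f_k$ to be the real Fourier basis, and let $e_k$ be the corresponding normalised trigonometric function on $\mathbb T^d$.

\begin{Theorem}\label{th:torus}
Let $P$ be the lazy simple random walk on $\Z_n^d$, let $a_N=n$ and fix $y_0>0$. For every $s>(d-1)/2$, the field $\sum_{k\ge2}\xi^N_k(\lfloor Nny_0\rfloor)e_k$ converges in law in $H^{-s}(\mathbb T^d)$. The limit is the centred Gaussian field with covariance $(1-e^{-2y_0\sqrt{\mathcal L}})/(2\sqrt{\mathcal L})$ on mean-zero functions, where $\mathcal L=-\frac1{2d}\Delta_{\mathbb T^d}$.
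\end{Theorem}

The limit does not belong to $H^{-(d-1)/2}$. In~\cite{BSY} this convergence is stated under a second-moment hypothesis~(H), whose verification is not carried out there. We do not use~(H).

Finally, our lower bound argument applies in the plane. Let $\bB_r=\{u\in\Z^2:|u|<r\}$.

\begin{Theorem}\label{th:plane}
Let $A(t)$ be the IDLA cluster of $t$ particles started at the origin of $\Z^2$, and let $r=\sqrt{t/\pi}$. There is $c>0$ such that, as $t\to\infty$,
\[\PP\big(\bB_{r-c\log r}\not\subseteq A(t)\ \text{ and }\ A(t)\not\subseteq\bB_{r+c\log r}\big)\to1.\]
\end{Theorem}

\subsection{Related results}
For the cycle base, a logarithmic upper bound is stated in~\cite{JLS4} for $T=O(N^2)$ and proved at all polynomial times by Levine and Silvestri~\cite{LS}. For more general bases, Silvestri~\cite{S} gave the bound $\sqrt{\tau_{\rm mix}}\log^2N$, which~\cite{BSY} improved. In $\Z^2$, Asselah and Gaudilli\`ere~\cite{AG3} found fluctuations of order $\sqrt{\log r\log\log r}$ along a subsequence. They conjectured that both the inner and the outer error exceed $c\log r$ infinitely often \cite[Remark~1.5]{AG3}, and Theorem~\ref{th:plane} implies this. The order $\log r$ was also predicted from the GFF in~\cite{JLS4}.

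\subsection{Overview of the proof}
We use throughout the harmonic martingales of Jerison, Levine and Sheffield. For Theorem~\ref{th:GFF}, we replace the maximal fluctuation bound by one-site estimates in which $\log N$ does not appear. As in the Efron--Stein argument of~\cite{BSY}, we measure the influence of one particle through the abelian property. We do so inside a Doob decomposition, and this shows that each mode is close in $L^2$ to an explicit sum of independent variables.

The outer bound in Theorem~\ref{th:max} needs a substitute for the thin tentacle lemma of~\cite{JLS1} that uses no geometry. We prove one for a directed process which dominates IDLA. The lower bounds combine a second moment argument, modelled on the $L^2$ phase of multiplicative chaos~\cite{K}, with a variant of the deep hole argument of~\cite{AG3}.

\subsection{Organization of the article}
Sections~\ref{sec:prelim} and~\ref{sec:apriori} contain the basic identities and the one-site estimates. Theorem~\ref{th:GFF} is proved in Section~\ref{sec:GFF}, Theorem~\ref{th:max} in Section~\ref{sec:max}, and Theorems~\ref{th:torus} and~\ref{th:plane} in Section~\ref{sec:last}. Constants $c,C$ may change from line to line.

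\section{Discrete harmonic functions and IDLA}\label{sec:prelim}
We write sites as $u=(x_u,y_u)$ and regard functions on $V$ as functions on the cylinder. Unless a starting point is indicated, $S=(S_n)$ is a cylinder walk started uniformly on level $0$. Its height is $Y_n$, we put $\tau_y=\min\{n:Y_n\ge y\}$, and $\tau_B$ is the exit time from a set $B$. Given the whole sequence $Y$, the horizontal coordinate of each $S_n$ is uniform.

\subsection{Hitting distributions}
Let $Q(x,x')=\PP_{(x,0)}(S_{\tau_1}=(x',1))$. The function $f_k(x)e^{q_ky}$ is harmonic and bounded on each half-cylinder, so $Qf_k=e^{-q_k}f_k$. Thus $Q$ is symmetric, stochastic and positive definite, and
\begin{equation}\label{eq:kappa}
|Q^r(x,z)-1/N|\le\kappa_r,\qquad\sum_x(Q^r(x,z)-1/N)^2\le\kappa_{2r}.
\end{equation}
The second relation is an equality for transitive bases. Since $\kappa_r\le e^{-rq_2}$ and $\kappa_r$ decreases in $r$,
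\begin{equation}\label{eq:g}
g(s)\le1+\min\{s,1/q_2\},\qquad r\kappa_r\le g(r),\qquad g(ts)\le2t\,g(s)\quad(t\ge1).
\end{equation}
For lazy simple random walk on a connected regular graph, Lyons and Oveis Gharan \cite[Theorem~1.3]{LO} show that $N^{-1}\sum f_k(x)^2<14\sqrt\delta$ for all $x$ and $\delta>0$, where the sum is over $k\ge2$ with $1-\lambda_k\le\delta$. For such bases it follows that
\begin{equation}\label{eq:regular}
q_2\ge c/N,\qquad\kappa_r\le C/r,\qquad g(\infty)\le C\log N.
\end{equation}

Let $G_b(u,v)$ be the expected number of visits to $v$ before $\tau_b$, starting from $u$. It is symmetric, and a last-step decomposition gives $G_{j+1}((x,j),(z,y))=4Q^{j+1-y}(z,x)$ for $y\le j$. Splitting the walk at the times $\tau_j$ yields
\begin{equation}\label{eq:green}
G_b((x,y'),(z,y))=4\sum_{j=\max\{y,y'\}+1}^{b}Q^{2j-1-y-y'}(x,z).
\end{equation}
We shall also use that
\begin{equation}\label{eq:harnack}
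Q^r(x,z)/r\ \text{ is non-increasing in }r\ge1.
\end{equation}
To see this, run the walk in continuous time, so that its two coordinates are independent. The hitting time theorem gives $Q^r=\int_0^\infty\frac rs\,\PP(Y_s=r)\,e^{s(P-I)/2}\,ds$, and $\PP(Y_s=r)$ decreases in $r\ge0$.

\subsection{Stopped clusters and martingales}
For $b\ge1$, modify the process by freezing each particle that reaches level $b$. Let $\bar X_t$ be the site where particle $t$ settles or freezes. Let $\bar A_b(t)\subseteq R_{b-1}$ consist of $R_0$ and the settling sites, and let $\eta_b(x)$ be the number of particles frozen at $(x,b)$ by time $T$. By induction, $\bar A_b(t)\subseteq A(t)$.

The abelian property~\cite{DF} says that the law of the final cluster does not depend on the order in which particles are moved. We may therefore build $A(T)$ level by level, in waves as in~\cite{AG1,AG3}. To pass from $b$ to $b+1$, one particle settles at each site with $\eta_b\ge1$, and the others walk until they settle or reach level $b+1$. In this construction
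\begin{equation}\label{eq:dom}
\eta_{b+1}\le\text{the result of moving each particle of $(\eta_b-1)_+$ by one $Q$-step,}
\end{equation}
the steps being independent.

If $\psi$ is bounded on $R_b$ and harmonic on $R_{b-1}$, then the conditional mean of $\psi(\bar X_t)$ given the past is the mean of $\psi$ on level $0$. For a martingale $M$ with $M_0=0$, write $[M]$ for the sum of its squared increments. If these increments are at most $1/(2\theta)$ in absolute value, the inequality $e^{s-s^2}\le1+s$ for $|s|\le1/2$ gives
\begin{equation}\label{eq:exp}
\E\exp(\theta M-\theta^2[M])\le1.
\end{equation}

For a bounded function $\varphi$ put $\varphi^B(u)=\E_u\varphi(S_{\tau_B})$. Let $B_j$ be the cluster built from the walks $S^i$ with $i\le T$ and $i\ne j$. It contains $A(j-1)$ and has the law of $A(T-1)$.

\begin{Lemma}\label{le:doob}
Let $F=\sum_{u\in A_+(T)}\varphi(u)$. Let $\ell_j$ be a bounded mean-zero function of $S^j$, and let $c_j$ be a bounded function of $B_j$. Then
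\[\E\Big(F-\E F-\sum_{j\le T}\ell_j\Big)^2\le\sum_{j\le T}\E\big(\varphi^{B_j}(X_j)-\ell_j-c_j\big)^2.\]
\end{Lemma}

\begin{proof}
Let $\cG_j=\sigma(S^1,\dots,S^j)$. Given $\cG_j$, the abelian property allows us to add the last $T-j$ particles to $A(j-1)$ first, and then to release one particle from $X_j$. Hence
\[\E[F\mid\cG_j]=\E\Big[\sum_{u\in B_j\setminus R_0}\varphi(u)\Bigm|\cG_j\Big]+\E[\varphi^{B_j}(X_j)\mid\cG_j].\]
The first term is $\cG_{j-1}$-measurable, as is $\E[c_j\mid\cG_j]$. So the $j$-th Doob increment of $F-\sum_i\ell_i$ is $\E[\varphi^{B_j}(X_j)-\ell_j-c_j\mid\cG_j]$ minus its conditional mean given $\cG_{j-1}$. These increments are orthogonal.
\end{proof}

\section{A priori one-site bounds}\label{sec:apriori}
The first estimate is a cylinder analogue of the directional bound in~\cite{AG3}.

\begin{Lemma}\label{le:hole}
Let $T\ge Nb$, let $v=(z,y)$ with $1\le y<b$, and put $d=b-y$. Then
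\[\PP(v\notin\bar A_b(T))\le\exp\Big(-\frac{d^2}{64\,(g(b)+d/N)}\Big).\]
\end{Lemma}

\begin{proof}
Let $\phi=\frac14G_b(\cdot,v)$, which vanishes on level $b$. By~\eqref{eq:green}, its mean on level $y'$ is $\bar\phi(y')=(b-\max\{y,y'\})/N$. On that level, $\phi-\bar\phi(y')$ is a sum of at most $d$ terms $Q^r(\cdot,z)-1/N$ with $r>|y-y'|$. By~\eqref{eq:kappa},
\[0\le\phi\le\phi(v)\le g(b)+d/N,\qquad\sum_{u\in R_{b-1}\setminus R_0}(\phi(u)-\bar\phi(y_u))^2\le2d^2g(b).\]
Put $\theta=\frac1{16}(g(b)+d/N)^{-1}$ and $\Lambda(s)=-\log(1-\theta s)$. While $v$ is vacant, a particle stops no later than its first visit to $v$, so $\phi(\bar X_t)$ has conditional mean $d/N$. Therefore
\[\mathbf 1\{v\notin\bar A_b(t)\}\exp\Big(t\Lambda(d/N)-\sum_{s\le t}\Lambda(\phi(\bar X_s))\Big)\]
is a supermartingale. Settled particles occupy distinct sites and frozen particles contribute nothing, so
\[\log\PP(v\notin\bar A_b(T))\le-T\Lambda(d/N)+\sum_{u\in R_{b-1}\setminus R_0}\Lambda(\phi(u)).\]
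On the relevant range $0\le\Lambda''\le4\theta^2$, and $\Lambda(0)=0$. Hence the last sum is at most
\[N\sum_{y'=1}^{b-1}\Lambda(\bar\phi(y'))+4\theta^2d^2g(b)\le N(b-d/2)\Lambda(d/N)+\theta d^2/4.\]
Since $T\ge Nb$ and $\Lambda(s)\ge\theta s$, the logarithm is at most $-\theta d^2/4$.
\end{proof}

\begin{Proposition}\label{pr:site}
For all $p$ and $C_0$ there is $C$ with the following property. If $d=|y_v-T/N|\ge1$ and $g(T/N)\le C_0d^{3/2}$, then $\PP(D_T(v)\ne0)\le Cd^{-p}$.
\end{Proposition}

\begin{proof}
We may assume $d\ge3$. Let $b=\max\{1,\lfloor T/N\rfloor\}$ and $\sigma^2=g(b)$, so that $\sigma\le Cd^{3/4}$. For $y_v<T/N$ apply Lemma~\ref{le:hole}. For $y_v>T/N$ we first show that, for each $k\ge2$,
\begin{equation}\label{eq:moments}
\|\eta_j(z)\|_{L^k}\le C_k\sigma\qquad(j\ge b,\ z\in V).
\end{equation}
Let $H(u)=Q^{b-y_u}(x_u,z)$ and $M=\sum_{t\le T}(H(\bar X_t)-1/N)$. Let $Z$ be the sum of $H$ over $R_{b-1}\setminus\bar A_b(T)$, and let $NZ'$ be the size of this set. Since $H$ sums to $1$ on each level, Minkowski's inequality and Lemma~\ref{le:hole} give $\|Z\|_{L^k}+\|Z'\|_{L^k}\le C_k\sigma$. At most $N(2+Z')$ particles are frozen, so
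\[\eta_b(z)\le M+2+Z,\qquad[M]\le\sigma^2+\eta_b(z)+2+Z'.\]
Burkholder's inequality yields $\|\eta_b(z)\|_{L^k}\le C_k(\sigma+\|\eta_b(z)\|_{L^k}^{1/2})$, which proves~\eqref{eq:moments} for $j=b$. For $j>b$, by~\eqref{eq:dom}, $\eta_j(z)$ is dominated by a sum of conditionally independent Bernoulli variables with total mean $Q^{j-b}\eta_b(z)$. So~\eqref{eq:moments} follows.

Put $m_j=\max_x\E\eta_j(x)$. For $\Lambda\ge1$ and an integer $\eta\ge0$ we have $(\eta-1)_+\le(1-1/\Lambda)\eta+(\eta/\Lambda)^k$. By~\eqref{eq:dom} and~\eqref{eq:moments},
\[m_{j+1}\le(1-1/\Lambda)m_j+(C_k\sigma/\Lambda)^k,\qquad\text{so}\qquad m_{b+i}\le C\sigma e^{-i/\Lambda}+\Lambda(C_k\sigma/\Lambda)^k.\]
Taking $\Lambda=i^{7/8}$ gives $m_{b+i}\le Ci^{1-k/8}$ for $i\ge d-1$.

Finally, $v$ can be filled only in a wave that starts from a level $j\ge y_v$. By~\eqref{eq:green}, the expected number of visits to $v$ in that wave is at most $4m_j$. Sum over $j$ and take $k$ large.
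\end{proof}

\section{Proof of Theorem~\ref{th:GFF}}\label{sec:GFF}
Put $h_j=\lfloor j/N\rfloor$, and let $U_j$ be the horizontal position of $S^j$ when it first reaches level $h_j$. The variables $U_j$ are independent and uniform on $V$.

\begin{Proposition}\label{pr:linear}
Fix $C_0$. Let $a\ge1$, $w=\lceil a^{2/3}\rceil$ and $h=\lfloor T/N\rfloor$. Assume that $h\le C_0a$ or that $q_2\ge1/(C_0a)$. Let $f=f_k$ and $q=q_k$, where $k\ge2$ and $q\le C_0/a$. Let $\varphi(x,y)=\beta(y)f(x)$ with $|\beta|\le1$, and put $\omega=\max_{|y-h|\le w}|\beta(y)-\beta(h)|$. Then
\[
\frac1{Na}\,\E\Big(\laa D_T-\E D_T,\varphi\raa-\beta(h)\sum_{j\le T}e^{-q(h-h_j)}f(U_j)\Big)^2\to0
\]
as $a\to\infty$ and $\omega\to0$, uniformly in all other parameters.
\end{Proposition}

Constants in this section depend on $C_0$, and $a$ is large. Let $\epsilon(d)=1$ for $d<w$, including negative $d$, and let $\epsilon(d)=Cd^{-20}$ for $d\ge w$. Consider a random set $B\supseteq R_0$ of bounded height. Call it \emph{flat at} $h'\in\Z_{\ge0}$ if $\PP(v\in B\triangle R_{h'})\le\epsilon(|y_v-h'|)$ for all $v$. By~\eqref{eq:g} we have $g(T/N)\le Ca$. So by Proposition~\ref{pr:site}, $A(t)$ is flat at $h'$ whenever $t\le T$ and $|h'-t/N|\le1$.

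For $B$ flat at $h'$ and $d\ge w$, let $\cE(B,d)$ be the event that $S_{\tau_{h'+d}}\in B$ or that $S$ visits $R_{h'-d}\setminus B$ before $\tau_{h'+d}$. Outside this event, $\tau_B\le\tau_{h'+d}$ and $|Y_{\tau_B}-h'|\le d$. The eigenfunction $f$ may be concentrated on a small set, so we need a weighted bound for $\cE(B,d)$.

\begin{Lemma}\label{le:weight}
Let $B,B'$ be flat, possibly at different heights, with $(B,B')$ independent of $S$. Let $\rho$ be $\tau_{B'}$ or some $\tau_y$. Then $\E[f(S_\rho)^2;\cE(B,d)]\le Cd^{-2}$ for $d\ge w$.
\end{Lemma}

\begin{proof}
Let $B$ be flat at $h'$ and $B'$ at $h''$. A union bound gives $\PP(\cE(B,d)\mid S)\le\Theta$, where
\[\Theta=\epsilon(d)+\sum_{n<\tau_{h'+d}}\epsilon(h'-Y_n)\mathbf 1\{Y_n\le h'-d\}.\]
This depends only on $Y$, and $\E\Theta\le Cd^{-18}$ by~\eqref{eq:green}. Since $\E[f(S_n)^2\mid Y]=1$ for every $n$, the case $\rho=\tau_y$ follows.

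Now let $\rho=\tau_{B'}$ and $J_n=\max_{i\le n}Y_i$. If $\rho=n$, then $S_n\notin B'$ and $S_{\tau_{J_n-1}}\in B'$. Hence
\[\PP(\rho=n\mid S)\le\theta_n:=\epsilon(h''-Y_n)^{1/2}\,\epsilon(J_n-1-h'')^{1/2},\]
which again depends only on $Y$. The number of $n$ with $(Y_n,J_n)=(y,j)$ is dominated by a geometric variable of mean $4(j+1-y)$. Summing over $y\le j$ gives $\|\sum_n\sqrt{\theta_n}\|_{L^2}\le Cw^3$. Therefore
\[\E[f(S_\rho)^2;\cE(B,d)]\le\sum_n\E\big[f(S_n)^2\sqrt{\theta_n\Theta}\big]=\E\Big[\sqrt\Theta\sum_n\sqrt{\theta_n}\Big]\le Cw^3d^{-9}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:linear}]
Write $\|\cdot\|$ for the $L^2(\PP)$ norm. Let $\psi_0=f(x)e^{q(y-h)}$, $\psi=\beta(h)\psi_0$ and $\tau^+=\tau_{h+w}$. Then $\psi_0(S_{n\wedge\tau^+})$ is a bounded martingale, and $\|\psi_0(S_{\tau_y})\|=e^{q(y-h)}$ for $y\ge0$. Also $|\psi_0|\le C|f|$ on $R_{h+w}$.

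\emph{Step 1: replacement.} Let $B$ be flat at $h$ and independent of $S$. Outside $\cE(B,w)$ we have $\tau_B\le\tau^+$, and $|\varphi-\psi|\le C(\omega+w/a)|\psi_0|$ at $S_{\tau_B}$. On $\cE(B,w)$ we use Lemma~\ref{le:weight}. This gives
\begin{equation}\label{eq:replace}
\|\varphi(S_{\tau_B})-\psi(S_{\tau_B\wedge\tau^+})\|^2\le C(\omega^2+w/a),\qquad\|\varphi(S_{\tau_B})\|\le C.
\end{equation}

\emph{Step 2: a bound for every particle.} Fix $j$, and take $S=S^j$, $B=B_j$ and $\rho=\tau_{A(j-1)}\le\tau_B$. Put
\[\ell_j=\psi(S_{\tau_{h_j}})=\beta(h)e^{-q(h-h_j)}f(U_j).\]
We work in the filtration of $S$, enlarged by the other walks. Conditioning at time $\rho$ in~\eqref{eq:replace} gives $\|\varphi^B(X_j)-\psi(S_{\rho\wedge\tau^+})\|^2\le C(\omega^2+w/a)$.

Let $\rho'$ be the median of $\tau_{h_j-w}$, $\rho$ and $\tau_{h_j+w}$. It equals $\rho\wedge\tau^+$ outside $\cE(A(j-1),w)$, so $\|\psi(S_{\rho\wedge\tau^+})-\psi(S_{\rho'})\|^2\le Cw^{-2}$ by Lemma~\ref{le:weight}. Both $\rho'$ and $\tau_{h_j}$ are stopping times between $\tau_{h_j-w}$ and $\tau_{h_j+w}$. By orthogonality of martingale increments,
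\[\|\psi(S_{\rho'})-\ell_j\|^2\le4\big(\|\psi(S_{\tau_{h_j+w}})\|^2-\|\psi(S_{\tau_{h_j-w}})\|^2\big)\le Cw/a.\]
Altogether,
\begin{equation}\label{eq:young}
\|\varphi^{B_j}(X_j)-\ell_j\|^2\le C(\omega^2+w/a).
\end{equation}
If $h\le C_0a$, then $T\le CNa$ and Lemma~\ref{le:doob} completes the proof.

\emph{Step 3: old particles.} Suppose that $r=h-h_j\ge4w$. Put $d=\lfloor r/4\rfloor$, $y_1=h_j+d$ and $y_2=h-d$. The set $B'=B\cup R_{y_2}$ is flat at $h$. The function $\chi=\varphi^{B'}$ is bounded and harmonic on $R_{y_2}$; let $c_j$ be its mean on level $y_2$.

The times $\tau_B$ and $\tau_{B'}$ agree outside $\cE(B,d)$. Conditioning at time $\rho$ and using Lemma~\ref{le:weight}, we get $\|\varphi^B(X_j)-\chi(S_\rho)\|^2\le Cr^{-2}$. Next, $\chi(S_\rho)$ and $\chi(S_{\rho\wedge\tau_{y_1}})$ are conditional expectations of $\varphi(S_{\tau_{B'}})$, and $\{\rho>\tau_{y_1}\}\subseteq\cE(A(j-1),d)$. Hence
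\[\|\chi(S_\rho)-\chi(S_{\rho\wedge\tau_{y_1}})\|^2\le\E[\varphi(S_{\tau_{B'}})^2;\rho>\tau_{y_1}]\le Cr^{-2}.\]
Finally, $\chi(\cdot,y_1)=Q^{y_2-y_1}\chi(\cdot,y_2)$ and $y_2-y_1\ge r/2$. By~\eqref{eq:replace} for $B'$,
\[\|\chi(S_{\rho\wedge\tau_{y_1}})-c_j\|^2\le\|\chi(S_{\tau_{y_1}})-c_j\|^2\le e^{-q_2r}\|\chi(S_{\tau_{y_2}})\|^2\le Ce^{-q_2r}.\]
Since $\|\ell_j\|\le e^{-q_2r}$, we conclude that
\begin{equation}\label{eq:old}
\|\varphi^{B_j}(X_j)-\ell_j-c_j\|^2\le C(r^{-2}+e^{-q_2r}).
\end{equation}
Assume $q_2\ge1/(C_0a)$ and fix $L\ge1$. In Lemma~\ref{le:doob}, use~\eqref{eq:young} when $h-h_j\le La$ and~\eqref{eq:old} otherwise. The quantity in the proposition is then at most $C(L(\omega^2+w/a)+a^{-2}+e^{-L/C_0})$. Since $L$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:GFF}]
We have $a_Nq_k\to\gamma_k$. By Proposition~\ref{pr:linear}, in all three parts we may replace $\xi_k^N(T)$ by
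\[(Na_N)^{-1/2}\sum_{j\le T}e^{-q_k(\lfloor T/N\rfloor-h_j)}f_k(U_j).\]
Moreover, the variable in (a) is $\sum_k\alpha_k(y_0)\xi_k^N(T)+o(1)$ in $L^2$. The summands are independent and centred. They are bounded by $a_N^{-1/2}$, because $|f_k|\le\sqrt N$. Different modes are uncorrelated. For mode $k$, the covariance at rescaled times $y\le y'$ tends to $\int_0^ye^{-\gamma_k(y+y'-2s)}ds$ in (a) and (b), and to $\int_{-\infty}^ye^{-\gamma_k(y+y'-2s)}ds$ in (c). The Lindeberg--Feller theorem finishes the proof.
\end{proof}

\section{Maximal fluctuations}\label{sec:max}

\subsection{The inner bound and the frozen particles}\label{sec:inner}
Let $g$ be as in Theorem~\ref{th:max}. Put $L=\log(Ng)$, $\ell=\lceil\sqrt{gL}\rceil$ and $b=\max\{1,\lfloor T/N\rfloor\}$. By~\eqref{eq:g}, $\ell\le C\max\{T/N,\log N\}$, and hence
\begin{equation}\label{eq:ell}
g(\ell)\le Cg,\qquad\kappa_\ell\le Cg/\ell.
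\end{equation}
Let $d_0=\lceil C_\nu\ell\rceil$ and $E=\{R_{b-d_0}\subseteq\bar A_b(T)\}$. By Lemma~\ref{le:hole}, for $C_\nu$ large,
\begin{equation}\label{eq:inner}
\PP(E^c)\le N\sum_{d\ge d_0}\big(e^{-d^2/(128g)}+e^{-dN/128}\big)\le N^{-\nu-1}.
\end{equation}
This is the inner bound. We next show that, with $m=C'_\nu\ell$ and $C'_\nu$ large,
\begin{equation}\label{eq:frozen}
\PP\big(E\cap\{\max_zQ^\ell\eta_b(z)>m\}\big)\le N^{-\nu-1}.
\end{equation}
Fix $z$. Let $Z=Q^\ell\eta_b(z)$, $H(u)=Q^{b+\ell-y_u}(x_u,z)$ and $M=\sum_{t\le T}(H(\bar X_t)-1/N)$. On $E$ at most $N(d_0+1)$ particles are frozen. By~\eqref{eq:kappa}, on this event
\[M\ge Z-d_0-1,\qquad[M]\le g+\kappa_\ell(Z+d_0+1).\]
By~\eqref{eq:ell} we may take $\theta=c\ell/g$ with $\theta\kappa_\ell\le1/2$. On $E\cap\{Z>m\}$ we then have
\[\theta M-\theta^2[M]\ge\theta\big(m/2-\tfrac32(d_0+1)\big)-\theta^2g\ge(\nu+2)L.\]
Now~\eqref{eq:exp} and a union bound over $z$ give~\eqref{eq:frozen}.

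\subsection{The outer bound}
Consider the following \emph{directed process}. Finitely many particles have independent paths $\pi_i=(\pi_i(y))_{y\ge0}$, each a Markov chain on $V$ with kernel $Q$. We assume that, for some $m\ge1$,
\begin{equation}\label{eq:intensity}
\sum_i\PP(\pi_i(y)=x)\le m\qquad\text{for all }x,y.
\end{equation}
It suffices to check this for $y=0$. We identify $\pi_i$ with the set of sites $(\pi_i(y),y)$. Starting from the empty set, each particle in turn settles at the first vacant site of its path. Call the final cluster $B$.

By induction, deleting one particle removes exactly one site from $B$ and adds none. The numbers of particles reaching the sites of successive levels evolve by the rule on the right side of~\eqref{eq:dom}. In particular, the law of $B$ does not depend on the order of the particles. Put $y_0=\lceil20m\rceil$.

\begin{Lemma}\label{le:product}
Every finite set $W$ of sites of height at least $y_0$ satisfies $\E\,2^{-|W\setminus B|}\le(3/4)^{|W|}$.
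\end{Lemma}

\begin{proof}
Retain each particle independently with probability $t\in[0,1]$, and let $B_t$ be the resulting cluster. Put
\[F_t(W)=\E\,2^{-|W\setminus B_t|},\qquad a_t(y)=\tfrac12\exp\big(\tfrac14(3/4)^{y-20mt}\big).\]
Note that $a_t(y)\le3/4$ for $y\ge20mt$. It suffices to prove that $F_t(W)\le\prod_{v\in W}a_t(y_v)$ for all $W$ in any given slab $V\times\{0,\dots,y^*\}$.

Differentiate in $t$ using Russo's formula, letting particle $i$ move last. Adding this particle doubles $2^{-|W\setminus B_t|}$ if it settles in $W$, and otherwise changes nothing. If it settles in $W$, then the part $\pi_i'$ of its path before the first visit to $W$ lies in the cluster of the other particles. That cluster is independent of $\pi_i$ and contained in $B_t$. Hence
\[\frac d{dt}F_t(W)\le\sum_i\E\big[F_t(W\cup\pi_i');\ \pi_i\cap W\ne\emptyset\big].\]
The desired inequality is strict at $t=0$ for non-empty $W$. Suppose that $t$ is the first time at which equality holds for some non-empty $W$. Discarding the sites of $\pi'_i$ below height $20mt$ can only increase $F_t(W\cup\pi_i')$. So by~\eqref{eq:intensity},
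\[\frac d{dt}\log F_t(W)\le\sum_{v\in W}m(3/4)^{y_v-20mt-1}<\sum_{v\in W}\frac d{dt}\log a_t(y_v),\]
because $4/3<5\log(4/3)$. This contradicts the choice of $t$.
\end{proof}

\begin{Proposition}\label{pr:tentacle}
Let $n\ge y_0$ be an integer, and let $g_*\ge g(n)$ satisfy $n\le Ng_*$. The probability that some particle reaches level $y_0+n$ is at most $CNm\,e^{-cn^2/g_*}$, where $c,C$ are absolute constants.
\end{Proposition}

\begin{proof}
Let $I=\{y_0,\dots,y_0+n-1\}$. There are at most $Nm$ particles. If one of them reaches level $y_0+n$, then its path over $I$ lies in the cluster of the others. So Lemma~\ref{le:product} gives the bound $Nm(3/4)^n$, which suffices when $n/g_*$ is bounded. Fix a small $\delta\le1/64$ and put $M=\delta n^2/g_*$. We may now assume that $M\ge n$ and that $n$ is large.

\emph{Step 1: types.} Let $W\subseteq V\times I$ meet every level of $I$, with $|W|\le M$. A level has \emph{type} $j\ge0$ if it contains at least $2^j$ and fewer than $2^{j+1}$ sites of $W$. Let $n_j$ be the number of levels of type $j$, and put $k_j=\lfloor n_j/2\rfloor$. Let $J$ be the set of $j$ such that $2^j\le2M/n$ and $n_j\ge n/(4\log_2(4n))$. Fewer than $n/2$ levels have more than $2M/n$ sites, and at most $\log_2(4n)$ types satisfy the first condition. Hence
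\begin{equation}\label{eq:types}
\sum_{j\in J}k_j\ge n/12,\qquad k_j\ge cn/\log n\quad(j\in J).
\end{equation}
The lowest $k_j$ levels of type $j$ are called \emph{lower}, and the others \emph{upper}. A path is \emph{$j$-confined} if it lies in $W$ on at least three quarters of the lower levels of type $j$.

We bound $\mu_j=\sum_i\PP(\pi_i\text{ is $j$-confined})$ for fixed $W$ and $j\in J$. Let $r_j$ be the least $r\ge1$ with $\kappa_r\le2^{-j-5}$. Since $\kappa_n\le g_*/n\le2^{-j-5}$, we have $r_j\le n$. Thus
\begin{equation}\label{eq:rj}
\sum_{j\in J}2^{-j}r_j\le2+\sum_{r\le n}\ \sum_{j:\,2^{-j}<32\kappa_r}2^{-j}\le64g_*.
\end{equation}
Also $2^{j+1}(\kappa_{r_j}+1/N)\le1/8$. So from any site, a path lies in $W$ with probability at most $1/8$ on a given type-$j$ level that is at least $r_j$ higher.

List the lower levels of type $j$ in order, and divide them into classes according to their index modulo $r_j$. Consider a class of $s\ge1$ levels. The expected number of paths that lie in $W$ on at least half of them is at most
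\[2^s\cdot m2^{j+1}\cdot8^{1-s/2}=16m2^j2^{-s/2}.\]
For a $j$-confined path, the classes in which this happens contain at least $k_j/2$ levels in total. Since $s\ge k_j/r_j-1$, Markov's inequality gives
\begin{equation}\label{eq:mu}
\mu_j\le46\,m2^j\,2^{-k_j/(2r_j)}.
\end{equation}

\emph{Step 2: a witness.} Suppose that some particle reaches level $y_0+n$. Select it, and let $W\subseteq B$ be its path over $I$. While $|W|\le M$, look for a type $j\in J$ and a particle that settles in $W$ on an upper level of type $j$ but is not $j$-confined. If there is one, select it, add to $W$ its path from level $y_0$ to its settling site, and recompute the types.

The inclusion $W\subseteq B$ is preserved, and no particle is selected twice. Each selection adds at least $k_j/4\ge cn/\log n$ sites. So the number $k$ of selections after the first is at most $k^*=CM\log n/n$. At the end, either
\begin{itemize}
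\item[(i)] $|W|>M$; or
\item[(ii)] $|W|\le M$ and, for each $j\in J$, all particles that settle in $W$ on upper levels of type $j$ are $j$-confined.
\end{itemize}

In case (ii), there are at least $2^jk_j$ such particles for each $j\in J$, and few of them have been selected. Indeed, types can only increase. So a selected particle that settles on a level of final type $j$ added at least $cn/\log n$ sites to levels which then had fewer than $2^{j+1}$ sites. There are at most $2^{j+1}n$ such additions in all. Hence at most $C2^j\log n\le2^jk_j/2$ of these particles were selected. In case (ii) there are therefore disjoint families of unselected particles, one for each $j\in J$, consisting of $N_j=\lceil2^jk_j/2\rceil$ particles that are $j$-confined.

\emph{Step 3: the union bound.} We sum over sequences of $k+1$ distinct particles, together with $k$ levels. We require each particle after the first to lie in the current set $W$, of size at most $M$, at its chosen level. By~\eqref{eq:intensity}, the expected number of such sequences is at most $Nm(mM)^k$. Condition on their paths. Then $W$ is fixed, and the other paths are still independent.

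In case (i), the cluster of the other particles misses at most $k+1$ sites of $W$. By Lemma~\ref{le:product}, this has probability at most $2^{k+1}(3/4)^M$.

In case (ii), we use~\eqref{eq:mu} and the inequality $x^i/i!\le e^x$. The families exist with probability at most
\[\prod_{j\in J}\frac{\mu_j^{N_j}}{N_j!}\le\exp\Big(46m\sum_{j\in J}2^j-c\sum_{j\in J}\frac{2^jk_j^2}{r_j}\Big)\le\exp\big(10M-c'n^2/g_*\big).\]
The last step uses $20m\le n$, the Cauchy--Schwarz inequality, \eqref{eq:types} and~\eqref{eq:rj}. The constant $c'$ is absolute, so for small $\delta$ this bound is at most $e^{-M}$.

Finally, $mM\le n^3$ gives $k^*\log(2mM)=o(M)$ as $n\to\infty$. Summing over $k\le k^*$, we obtain the bound $CNm\,e^{-M/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:max}(a)]
We use the notation of Section~\ref{sec:inner}. Condition on $\eta_b$, and assume that $\max_zQ^\ell\eta_b(z)\le m$. By~\eqref{eq:dom}, $\eta_{b+\ell}$ is dominated by the result of moving the frozen particles independently according to $Q^\ell$. These particles satisfy~\eqref{eq:intensity}. By~\eqref{eq:dom} again, the configurations $\eta_{b+\ell+y}$ are dominated by the directed process that they generate.

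Take $n=k\ell\ge y_0$, where $k$ is a large integer depending on $\nu$. By~\eqref{eq:g} and~\eqref{eq:ell} we may take $g_*=Ckg$. Then $n\le Ng_*$ for large $N$, and $n^2/g_*\ge ckL$. By Proposition~\ref{pr:tentacle}, $A(T)$ reaches level $b+\ell+y_0+n$ with conditional probability at most $CNm\,e^{-ckL}\le N^{-\nu-1}$. Together with~\eqref{eq:inner} and~\eqref{eq:frozen}, this proves the claim.
\end{proof}

\subsection{The lower bound}
The following lemma produces a large value among many weakly correlated martingales.

\begin{Lemma}\label{le:chaos}
Let $X_1,\dots,X_{T'}$ be an adapted sequence of distinct elements of a finite set $U$, where $T'$ is a bounded stopping time. Let $(\phi_z)_{z\in\cZ}$ be finitely many functions on $U$ such that each $\phi_z(X_t)$ has conditional mean zero on $\{t\le T'\}$. Let $\theta>0$ satisfy $\theta|\phi_z|\le1/4$, and put $\Gamma(z,z')=\sum_{u\in U}|\phi_z(u)\phi_{z'}(u)|$. Outside an event of probability at most
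\begin{equation}\label{eq:chaos}
\frac4{|\cZ|^2}\sum_{z,z'}\big(e^{2\theta^2\Gamma(z,z')}-1\big),
\end{equation}
some $z$ satisfies $\sum_{t\le T'}\phi_z(X_t)\ge\frac\theta4\sum_{t\le T'}\phi_z(X_t)^2-\frac1\theta$.
\end{Lemma}

\begin{proof}
The products $Z_z=\prod_{t\le T'}(1+\theta\phi_z(X_t))$ have mean $1$. So do the products formed with $\phi_z+\phi_{z'}$. Since $(1+s)(1+s')\le(1+s+s')e^{2|ss'|}$ for $|s|,|s'|\le1/4$, we get $\E Z_zZ_{z'}\le e^{2\theta^2\Gamma(z,z')}$. By Chebyshev's inequality, the average of the $Z_z$ is at least $1/2$ outside an event of probability at most~\eqref{eq:chaos}. Choose $z$ with $Z_z\ge1/2$, and use $\log(1+s)\le s-s^2/4$.
\end{proof}

For the rest of this section, $P$ is the lazy simple random walk on a connected vertex-transitive graph and $N$ is large. We show that the largest scales never dominate $g$, using a spectral embedding as in~\cite{LO}.

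\begin{Lemma}\label{le:scales}
$g(\infty)\le Cg(N^{2/3})$.
\end{Lemma}

\begin{proof}
Let $q_2\le q\le N^{-2/3}$, and let $D$ be the number of $k\ge2$ with $q_k\le q$. Put $F(x)=D^{-1/2}(f_k(x))_k$, with $k$ running over these indices. By transitivity $|F(x)|=1$, and the pseudometric $\rho(x,x')=|F(x)-F(x')|$ is invariant under automorphisms.

Fix $o\in V$. Since $\sum_x\langle F(o),F(x)\rangle^2=N/D$, at most $4N/D$ vertices have $\rho(o,x)\le1$. Since $\sum_xF(x)=0$, some vertex has $\rho(o,x)\ge\sqrt2$. Since $1-\lambda_k\le q^2$ for the chosen indices,
\[\sum_xP^t(o,x)\rho(o,x)^2\le2tq^2.\]
Taking $t=1$ shows that every edge has length at most $2q\sqrt N$.

Let $\sqrt N\le r\le N^{2/3}/8$, and put $s=2qr\le1/4$. Edges have length at most $s$. So for each $0\le i\le1/(6s)$ there is a vertex whose distance from $o$ lies in $[3si,3si+s]$. The open balls of radius $s$ around these vertices are disjoint, have equal size, and lie within distance $1$ of $o$. Hence each has at most $24sN/D$ vertices.

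The ball around $o$ has $P^{r^2}(o,\cdot)$-measure at least $1/2$. By Cauchy--Schwarz, $P^{2r^2}(o,o)\ge cD/(Nqr)$. Also $\lambda_k^{2r^2}\le e^{-r^2q_k^2}\le e^{1/4}e^{-rq_k}$ for every $k$, so $\kappa_r+1/N\ge cD/(Nqr)$. Summing over $r$ gives
\[\frac D{Nq}\le\frac{Cg(N^{2/3})}{\log N}.\]
By~\eqref{eq:regular}, the values $q_k\le N^{-2/3}$ fall into $O(\log N)$ dyadic ranges. They therefore contribute at most $Cg(N^{2/3})$ to $N^{-1}\sum_{k\ge2}1/q_k$. By~\eqref{eq:gtrans}, so do the other values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:max}(b)]
Put $h=T/N$, $g=g(h)$ and $\ell=\lceil\sqrt{g\log N}\rceil\le Ch$. By (a) and~\eqref{eq:regular}, $\Delta(T)\le C_1\ell$ with high probability. Let $\eps>0$ be a small absolute constant.

\emph{Case 1: $g(\ell)\le\eps g$.} Put $J=\lfloor\min\{h,N^{2/3}\}\rfloor$ and $b=\lceil h+C_1\ell\rceil+1$. For $z\in V$ and $y\le b$ define
\[\phi_z(x,y)=Q^r(x,z)-Q^{r+J}(x,z),\qquad r=b+\ell-y.\]
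These functions are harmonic on $R_{b-1}$ and have mean zero on each level. We apply Lemma~\ref{le:chaos} with $U=R_b\setminus R_0$ and $\theta=c_1\ell/g$. The time $T'$ is the minimum of $T$ and the first time the cluster reaches level $b$.

By~\eqref{eq:kappa} and~\eqref{eq:g}, $|\phi_z|\le Cg/\ell$ and $\Gamma\le Cg$. By~\eqref{eq:harnack}, $\sum_z|\phi_z(x,y)|\le2\min\{1,J/r\}$, so $\sum_{z,z'}\Gamma(z,z')\le CNJ$. Hence~\eqref{eq:chaos} is at most $CN^{Cc_1^2-1/3}\log N$. For small $c_1$ this tends to zero, and $\theta|\phi_z|\le1/4$.

Suppose that $\Delta(T)\le C_1\ell$. Then $T'=T$, and the levels with $r\ge r_0$ are full, where $r_0\le C\ell$. By transitivity, $\sum_x\phi_z(x,y)^2\ge\kappa_{2r}/2-\kappa_{2J}$. Sum this over $r_0\le r\le J$, and use~\eqref{eq:regular}, \eqref{eq:g} and Lemma~\ref{le:scales}. We get
\[\sum_{u\in A_+(T)}\phi_z(u)^2\ge\tfrac14\big(g(J)-g(2r_0)\big)-J\kappa_{2J}\ge cg-Cg(\ell)\ge cg/2\]
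if $\eps$ is small. Since $1/\theta=o(\ell)$, with high probability some $z$ has $\sum_{u\in A_+(T)}\phi_z(u)\ge c\ell$. Full and empty levels contribute nothing to this sum, and every other level contributes at most $2$. So $2(2\Delta(T)+1)\ge c\ell$.

\emph{Case 2: $g(\ell)>\eps g$.} Put $n=\lfloor c_2\ell\rfloor$, $b=\lfloor h\rfloor$ and $T_0=N(b-4n)$, with $c_2$ small. At time $T_0$ there are at least $2nN$ vacant sites in $R_{b-2n}$. By Lemma~\ref{le:hole}, the expected number of them in $R_{b-4n}$ is at most $CN\sqrt g=o(nN)$. So with high probability some level $y\in(b-4n,b-2n]$ contains a set $H$ of at least $N/2$ vacant sites.

Condition on $A(T_0)$, and run each of the remaining $k\le5nN$ walks until it reaches level $b+2n$. Suppose that some $v\in H$ is missed by all of them. Then either $v\notin A(T)$ or the cluster reaches level $b+2n$. In both cases $\Delta(T)\ge n$. It remains to show that such a site exists with high probability.

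Put $d=b+2n-y\le6n$ and $G=G_{b+2n}$. By~\eqref{eq:green}, one walk hits a given $v\in H$ with probability
\[p=\frac{4d}{NG(v,v)}\le\frac{Cn}{Ng(n)}.\]
By~\eqref{eq:g}, $n^2/g(n)\le2n\ell/g(\ell)\le Cc_2\eps^{-1}\log N$. So $kp\le\frac1{10}\log N$ if $c_2$ is small.

Let $p_{vv'}\le p$ be the probability that one walk hits both $v$ and $v'$. Then $\sum_{v'\in H}p_{vv'}\le2p\sum_{v'\in H}G(v,v')\le8dp$. Both sites are missed by all the walks with probability $(1-2p+p_{vv'})^k\le(1-p)^{2k}e^{2kp_{vv'}}$. The number $Z$ of missed sites of $H$ therefore satisfies
\[\frac{\var Z}{(\E Z)^2}\le\frac2N\,e^{2kp}\cdot16\,kdp\le CN^{-4/5}\log^2N.\]
Hence $Z>0$ with high probability.
\end{proof}

\section{Tori and the plane}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{th:torus}]
Let $T=\lfloor Nny_0\rfloor$, $h=\lfloor T/N\rfloor$ and $\xi_k=\xi_k^N(T)$. By Theorem~\ref{th:GFF}, only tightness has to be proved. Since $nq_k$ is comparable to the frequency of $e_k$, it suffices to show that
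\begin{equation}\label{eq:tight}
\sum_{k\ge2:\,nq_k\le\mu}\E\xi_k^2\le C\mu^{d-1}\log^{d+1}(2\mu)\qquad(\mu\ge1).
\end{equation}
Indeed, a dyadic summation then bounds the second moment in $H^{-s'}$ for each $s'>(d-1)/2$, and this space embeds compactly in $H^{-s}$ for $s>s'$.

Parseval's identity and Theorem~\ref{th:max}(a) give $\sum_k\E\xi_k^2\le Cn^{d-1}\log^2N$. This proves~\eqref{eq:tight} for $\mu\ge cn/\log N$.

Now let $r$ be an integer with $C\log N\le r\le n$. Put $\varphi(u)=Q^{3r}(x_u,z)$ and $H(u)=Q^{2r+h-y_u}(x_u,z)$. By~\eqref{eq:harnack}, $\varphi\le3H$ where $|y_u-h|\le r$. With probability at least $1-N^{-4}$ we have $R_{h-r}\subseteq B_j\subseteq R_{h+r-1}$. In that case $X_j\in R_{h+r}$ and $\varphi^{B_j}(X_j)\le3H(X_j)$. The sites $X_j$ are distinct, and $Q^i(z,z)\le Ci^{-d}$ for $i\le Cn$. So Lemma~\ref{le:doob}, with $\ell_j=c_j=0$, gives
\[\var\sum_{u\in A_+(T)}\varphi(u)\le9\sum_{i=r}^{2r+h}Q^{2i}(z,z)+TN^{-4}\le Cr^{1-d}\log(2n/r).\]
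The sum of the left side over $z\in V$ equals $n\sum_{k\ge2}e^{-6rq_k}\E\xi_k^2$. Taking $r=\lfloor n/\mu\rfloor$ proves~\eqref{eq:tight} in the remaining range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
We use two known facts. First, there is $C_0$ such that $\bB_{r-C_0\log r}\subseteq A(t)\subseteq\bB_{r+C_0\log r}$ with probability tending to one~\cite{JLS1}. Second, the potential kernel $\mathfrak a$ is discrete harmonic off the origin and satisfies $\mathfrak a(u)=\frac2\pi\log|u|+\mathrm{const}+O(|u|^{-2})$ \cite[Theorem~4.4.4]{LL}. Put $U=\bB_{r+C_0\log r+1}$, and stop all martingales if the cluster leaves $\bB_{r+C_0\log r}$.

Fix a small $\eps\in(0,1/10)$; the constants $c,C$ below do not depend on it. Let $s=r^{1/3}$ and $J=r^{1-\eps}$, and identify $\mathbb R^2$ with $\mathbb C$. Choose $\lfloor r^{\eps/2}\rfloor$ lattice vectors $b$ of length $s+O(1)$ whose directions $e=b/|b|$ are at least $r^{-\eps/2}$ apart. Let $\cZ$ be the set of the points $z=re$. For each of them and for $\rho\in\{s,J\}$, put $k=\lfloor\rho/s\rfloor$, $n=\lceil r/|b|\rceil$ and
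\[\Psi_\rho(u)=\frac\pi{2k|b|}\big[\mathfrak a(u-(n+2k)b)-\mathfrak a(u-(n+k)b)\big],\qquad\psi_\rho=\Psi_\rho-\Psi_\rho(0).\]
The function $\psi_\rho$ is discrete harmonic on $U$ and vanishes at the origin. So its sum over the cluster is a martingale.

Write $\delta_\rho=\rho+|u-z|$. On $U$, up to an error $O(\rho^{-1}\delta_\rho^{-2})$, $\Psi_\rho(u)$ is the average of
\begin{equation}\label{eq:poisson}
\operatorname{Re}\frac1{r+\sigma-u\bar e}
\end{equation}
over $\sigma$ in an interval contained in $[c\rho,C\rho]$. Since $|r+\sigma-u\bar e|\asymp\delta_\rho$, the following bounds hold on $U$, with $\phi_z=\psi_s-\psi_J$:
\begin{itemize}
\item[(i)] $\Psi_s\ge0$, $|\psi_J|\le C/\delta_J$ and $|\phi_z|\le C\min\{1/\delta_s,J/\delta_s^2\}$;
\item[(ii)] $\phi_z\ge c/\delta_s$ if $Cs\le|u-z|\le cJ$ and $|\arg((z-u)\bar e)|\le\pi/4$;
\item[(iii)] $\Psi_s\le C(s/\delta_s^2+1/r)$ if $\big||u|-r\big|\le C_0\log r+1$.
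\end{itemize}

By (iii), the sum of $\Psi_s$ over the sites with $\big||u|-r\big|\le w$ is at most $Cw$, for $1\le w\le C_0\log r$. Moreover $|\sum_{u\in\bB_r}\psi_s(u)|\le C$. To see this, note that~\eqref{eq:poisson} is harmonic and so has the mean value property on the disc of radius $r$. Replacing the integral by the lattice sum costs $O(1)$ near the circle, by the bound in (iii), and $O(\sum\delta_s^{-3})=O(1)$ inside. The errors $O(s^{-1}\delta_s^{-2})$ sum to $o(1)$.

Let $\Delta_I,\Delta_O\ge0$ be the inner and outer errors of $A(t)$ relative to $\bB_r$. Since $\Psi_s\ge0$, $\Psi_s(0)=O(1/r)$ and $|\bB_r|=t+O(r)$, we obtain with high probability
\begin{equation}\label{eq:errors}
-C(1+\Delta_I)\le\sum_{u\in A(t)}\psi_s(u)\le C(1+\Delta_O)\qquad\text{for all }z\in\cZ.
\end{equation}

We now apply Lemma~\ref{le:chaos} with $\theta=c_1\sqrt\eps$. By (i), $\Gamma(z,z)\le C\log r$ and $\sum_U|\phi_z|\le CJ\log r$. For $z\ne z'$, every site is at distance at least $cr^{1-\eps/2}$ from one of the two points, so $\Gamma(z,z')\le Cr^{-\eps}\log r$. Thus~\eqref{eq:chaos} tends to zero if $c_1$ is small. By (ii), the sum of $\phi_z^2$ over $\bB_{r-C_0\log r}$ is at least $c\log r$. Hence, with high probability, some $z$ satisfies $\sum_{A(t)}\phi_z\ge c\sqrt\eps\log r$. Applying the lemma to $-\phi_z$, some $z'$ satisfies $\sum_{A(t)}\phi_{z'}\le-c\sqrt\eps\log r$.

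Finally, (i) gives $\sum_U\psi_J^2\le C\eps\log r$ for large $r$. By~\eqref{eq:exp} with $\theta=1$ and a union bound, with high probability $|\sum_{A(t)}\psi_J|\le C\eps\log r$ for all $z\in\cZ$. For small $\eps$ this is less than half of $c\sqrt\eps\log r$. Since $\psi_s=\phi_z+\psi_J$, it follows from~\eqref{eq:errors} that both $\Delta_I$ and $\Delta_O$ are at least a constant times $\log r$.
\end{proof}

\end{document}
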